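# The convergence time of dual methods for strongly convex programs is $\Theta(\varepsilon^{-2/5})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yu and Neely showed that the dual subgradient method finds an $\varepsilon$-approximate solution of a strongly convex program in $O(1/\varepsilon)$ Lagrangian minimizations. Acceleration gives $O(\varepsilon^{-1/2})$, which is usually regarded as optimal when there are many constraints. With the same assumptions, oracle and definition of approximate solution as Yu and Neely, we obtain $O(\varepsilon^{-2/5})$. If the Lagrange multiplier is measured in $\ell_1$ instead of $\ell_2$, the same method achieves $O(\varepsilon^{-1/3})$. The bounds contain no logarithms and do not depend on the number of variables or constraints. Both are optimal, even among randomized methods. The proof also removes the logarithmic factors from the recent $\widetilde O(t^{-3})$ rate for smooth convex minimization over the $\ell_1$ ball.

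## 1. Introduction

### 1.1 Setting

Write $\|\cdot\|$ for the Euclidean norm and $v_+$ for the coordinatewise positive part. Consider
$$
f^*=\min\{f(x):\ x\in X,\ g(x)\le 0\}
$$
under the assumptions of Yu and Neely [1]:

- $X\subseteq\mathbb R^d$ is closed and convex, and $f$ is continuous and $\alpha$-strongly convex on $X$.
- $g:X\to\mathbb R^m$ has convex components, and $\|g(x)-g(y)\|\le\beta\|x-y\|$.
- There are an optimal solution $x^*$ and a multiplier $\lambda^*\ge0$ with $q(\lambda^*)=f^*$, where
$$q(\lambda)=\min_{x\in X}\{f(x)+\langle\lambda,g(x)\rangle\}.$$

No differentiability is assumed. Put $L=\beta^2/\alpha$.

A *call* at $\lambda\ge0$ returns the Lagrangian minimizer $x(\lambda)$ together with $f(x(\lambda))$ and $g(x(\lambda))$. One iteration of the dual subgradient method is one call. As in [1], a point $x\in X$ is *$\varepsilon$-approximate* if
$$f(x)\le f^*+\varepsilon\qquad\text{and}\qquad g_k(x)\le\varepsilon\ \text{ for every }k.$$
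The *convergence time* is the number of calls after which all outputs are $\varepsilon$-approximate.

### 1.2 Previous results

The main theorem for general strongly convex programs in [1] is Theorem 3 there. With step size $1/L$ and initial multiplier $0$, the running average satisfies
$$f(\bar x_t)\le f^*,\qquad \max_k g_k(\bar x_t)\le 2L\|\lambda^*\|/t .$$

Accelerated dual methods improve the error to $O(t^{-2})$ and the convergence time to $O(\varepsilon^{-1/2})$ [2, 3, 4]. Augmented Lagrangian methods attain the same exponent [5, 6]. To my knowledge, this is the best known exponent for bounds independent of $m$ and $d$.

Ouyang and Xu [7] proved a lower bound of order $t^{-2}$ for affinely constrained strongly convex problems. Faster methods are known when $m=o(\varepsilon^{-1/2})$, using cutting planes [8]. However, the lower bound concerns Euclidean error, whereas the definition above treats each constraint separately.

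A second line of work concerns minimizing a Euclidean $L$-smooth convex function over an $\ell_p$ ball of radius $R$ in $\mathbb R^m$, with $p<2$. Guzmán [10] asked whether the lower bounds of [9] are attainable.

- Ouyang [11] obtained $O(LR^2/t^3)$ for quadratics and $p=1$.
- Martínez-Rubio, Bullins, Guzmán and Molina [13], building on [12], obtained $\widetilde O(LR^2/t^{1+2/p})$ in general.
- Loginov et al. [14] obtained $O(LR^2\log(2t)\log(2m)/t^3)$ for $p=1$, and bounds without logarithms for quadratics.

Applied to $q$, these theorems bound the dual gap. For $p=2$, the worst-case dual gap cannot decay faster than $t^{-2}$.

### 1.3 New results

Throughout, $C$ and the constants in $O(\cdot)$ are absolute unless stated otherwise.

**Theorem 1 (upper bound).** *Fix $s\in[2,\infty]$. There is a deterministic method, using only $L$, $m$ and $s$, whose output $\hat x_t$ after any number $t\ge1$ of calls is a convex combination of the returned points and satisfies*
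$$
f(\hat x_t)\le f^*,\qquad
\|g(\hat x_t)_+\|_s\le \frac{C\,L\,\|\lambda^*\|_p}{t^{\,2+1/p-1/s}}
$$
*simultaneously for every $p\in[1,2]$ and every multiplier $\lambda^*$.*

The criterion of [1] is the case $s=\infty$, for which the comparison is as follows.

| Method | Maximum violation | Convergence time |
|---|---|---|
| Yu–Neely | $O(L\lVert\lambda^*\rVert_2/t)$ | $O(\varepsilon^{-1})$ |
| Accelerated dual methods | $O(L\lVert\lambda^*\rVert_2/t^{2})$ | $O(\varepsilon^{-1/2})$ |
| Theorem 1, $p=2$ | $O(L\lVert\lambda^*\rVert_2/t^{5/2})$ | $O(\varepsilon^{-2/5})$ |
| Theorem 1, $p=1$ | $O(L\lVert\lambda^*\rVert_1/t^{3})$ | $O(\varepsilon^{-1/3})$ |

**Theorem 2 (matching lower bound).** *Fix $\alpha,\beta,R>0$, $p\in[1,2]$, $s\in[2,\infty]$ and $t\ge1$. Consider any randomized method that knows these parameters and $X$, accesses $f$ and $g$ through at most $t$ calls, and outputs any point $\hat x\in X$. There is an instance with $14t$ variables, $28t$ affine constraints and a multiplier satisfying $\|\lambda^*\|_p\le R$ on which, with probability at least $1/2$,*
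$$
\|g(\hat x)_+\|_s\ge\frac{LR}{8\,(14t)^{2+1/p-1/s}} .
$$

**Theorem 3 (smooth minimization without logarithms).** *Let $Q\subseteq\mathbb R^m$ be closed and convex with $0\in Q$, and let $p\in[1,2]$. Let $\varphi$ be convex with $L$-Lipschitz gradient on $Q$, and suppose it has a minimizer over $Q$ of $\ell_p$ norm at most $R$. Given $Q,L,R,p,t$, a deterministic method using at most $t$ first-order queries, all in $Q$, finds $y\in Q$ with*
$$\varphi(y)-\min_Q\varphi\le C\,LR^2/t^{1+2/p}.$$

For deterministic methods on the $\ell_1$ ball with $m>t$, the known lower bound is $LR^2/(16(t+1)^3)$ ([9]; [14, Theorem 1]). Theorem 3 therefore shows that the minimax rate there is $\Theta(LR^2/t^3)$.

These are results about the number of calls. Between calls, the method solves explicit convex programs built from the stored answers. The constants are large, and no claim is made about practical running time.

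### 1.4 Outline and credit

Here is the idea behind the exponent $5/2$. Let $R=\|\lambda^*\|$. About $N$ calls reduce the dual gap to $\Delta\approx LR^2/N^2$. Another $N$ calls suffice to explore, to accuracy $\Delta$, an $\ell_1$ ball of the much larger radius $r\approx\sqrt N R$, because $Lr^2/N^3\approx\Delta$. This produces an average of tangent planes of $q$ whose slope in every coordinate is at most about $\Delta/r\approx LR/N^{5/2}$. That slope bounds the constraint values of the corresponding primal average.

The main new tool is Lemma 4. It modifies the method of inscribed ellipsoids [15] by a linear penalty that cancels the dependence on dimension.

Several other ingredients come from earlier work. The accept-or-cut step follows the accelerated level methods of [14, 16]; see also [12, 13]. The split into large and small coordinates appears in [11, 12]. Reducing first the function value and then the slope follows Nesterov [17]. Primal recovery uses an accuracy certificate in the sense of [18].

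## 2. Preliminaries

A call at $v$ gives the affine function $\ell_v(\nu)=f(x(v))+\langle\nu,g(x(v))\rangle$. The following fact is standard.

**Lemma 1.** *For all $v,\nu\ge0$,*
$$
q(\nu)\le\ell_v(\nu)\le q(\nu)+\tfrac L2\|\nu-v\|^2. \tag{1}
$$

*Proof.* The first inequality follows from the definition of $q$. For $x\in X$, put $r=\|x-x(v)\|$. Strong convexity of the Lagrangian at $v$ and the Lipschitz bound on $g$ give
$$
f(x)+\langle\nu,g(x)\rangle\ \ge\ \ell_v(\nu)+\tfrac\alpha2r^2-\beta r\|\nu-v\|\ \ge\ \ell_v(\nu)-\tfrac L2\|\nu-v\|^2 .
$$
Minimize over $x$. ∎

Put $x_0=x(0)$, $\Gamma=\|g(x_0)_+\|_s$ and $\lambda_0=g(x_0)_+/L$. Since $f(x^*)+\langle\lambda^*,g(x^*)\rangle\le q(\lambda^*)$, we have $x(\lambda^*)=x^*$. Applying (1) with $(v,\nu)=(0,\lambda_0)$ and with $(v,\nu)=(\lambda^*,0)$ gives
$$
f(x_0)+\frac{\Gamma^2}{2L}\ \le\ q(\lambda_0)\ \le\ f^*\ \le\ q(0)+\frac L2\|\lambda^*\|^2. \tag{2}
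$$
As $q(0)=f(x_0)$, it follows that $\Gamma\le L\|\lambda^*\|$.

A *mixture* is a convex combination
$$(\bar x,F,G)=\sum_j\pi_j\,\bigl(x_j,f(x_j),g(x_j)\bigr)$$
of the answers received so far. Convexity gives $f(\bar x)\le F$ and $g(\bar x)\le G$. Let $\hat q\le f^*$ be the largest dual value at a point called so far, and define
$$
V=\min\{\|G_+\|_s:\ (\bar x,F,G)\text{ is a mixture with }F\le\hat q\}.
$$

**Output rule.** The method always outputs the point $\hat x$ of a mixture attaining $V$.

Thus $f(\hat x)\le f^*$ and $\|g(\hat x)_+\|_s\le V$. After a first call at $0$ we have $V\le\Gamma$, and further calls cannot increase $V$.

**Lemma 2.** *Suppose $\Gamma>0$ and calls have been made at $0$ and $\lambda_0$. If some mixture has $\|G_+\|_s\le\varepsilon$ and $F\le\hat q+\eta$ with $\eta\ge0$, then $V\le\varepsilon+2L\eta/\Gamma$.*

*Proof.* By (2), $f(x_0)\le\hat q-\Gamma^2/(2L)$. Give the answer at $0$ the weight
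$$\omega=\frac{\eta}{\eta+\Gamma^2/(2L)}\le\frac{2L\eta}{\Gamma^2},$$
and give the mixture the weight $1-\omega$. The result has $F\le\hat q$ and $\|G_+\|_s\le\varepsilon+\omega\Gamma$. ∎

## 3. A dimension-free cutting-plane lemma

All ellipsoids are full-dimensional, and $B$ denotes the Euclidean unit ball. The next lemma is a form of the volume argument behind the method of inscribed ellipsoids [15]. We need to know the center of the ellipsoid it produces, so we give a proof.

**Lemma 3.** *Let $E,E'$ be ellipsoids with centers $z,z'$, and suppose $z\notin\operatorname{int}E'$. Then $\operatorname{conv}(E\cup E')$ contains an ellipsoid with center $(z+z')/2$ and volume at least $\bigl(\tfrac98\operatorname{vol}E\cdot\operatorname{vol}E'\bigr)^{1/2}$.*

*Proof.* By affine invariance, assume $E=B$ and $E'=z'+DB$ with $D$ symmetric positive definite. The hypothesis becomes $\|D^{-1}z'\|\ge1$. Let $\gamma_i$ be the eigenvalues of $D$.

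*Case 1: some $\gamma_i\le1/2$.* The ellipsoid $z'/2+\frac12(I+D)B$ lies in $\frac12(E+E')$, and
$$
\frac{\det\frac12(I+D)}{\sqrt{\det D}}=\prod_i\frac{1+\gamma_i}{2\sqrt{\gamma_i}}\ge\sqrt{9/8}.
$$
Indeed, every factor is at least $1$, and a factor with $\gamma_i\le1/2$ is at least $\sqrt{9/8}$.

*Case 2: all $\gamma_i>1/2$.* Then $z'^\top D^{-1}z'\ge\frac12\|D^{-1}z'\|^2\ge\frac12$. Hence $A=D+\frac14z'z'^\top$ satisfies $\det A\ge\frac98\det D$.

Fix a direction $u$ and put $b=\frac12\langle u,z'\rangle$. The support function of $\operatorname{conv}(E\cup E')-z'/2$ at $u$ is
$$\mu=\max\{\|u\|-b,\ \|Du\|+b\}.$$
Since $\mu+b\ge\|u\|$ and $\mu-b\ge\|Du\|$, we have $\mu\ge0$ and
$$\mu^2\ge\|u\|\,\|Du\|+b^2\ge u^\top Au.$$
So the convex hull contains $z'/2+A^{1/2}B$, which has the required volume. ∎

Let $\psi$ be the Huber function: $\psi(r)=r^2/2$ for $|r|\le1$, and $\psi(r)=|r|-1/2$ otherwise. For an integer $n\ge1$, define the compact convex set
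$$T_n=\Bigl\{w\in\mathbb R^m:\ \sum_i\psi(w_i)\le n\Bigr\}.$$
For every $p\in[1,2]$,
$$
\{w:\|w\|_p\le n^{1/p}\}\ \subseteq\ T_n\ \subseteq\ 2nB. \tag{3}
$$
The first inclusion follows from $\psi(r)\le|r|^p$. For the second, every $w\in T_n$ satisfies $w_i^2\le4n\psi(w_i)$. This is clear if $|w_i|\le1$, and otherwise it follows from $|w_i|\le2\psi(w_i)\le2n$.

Write $[0,a]$ for the line segment from $0$ to $a$, and $\log^+r=\log\max\{1,r\}$.

**Lemma 4 (cutting rule).** *Given $a\in\mathbb R^m$ and $\sigma>0$, there is a deterministic rule that proposes points $u_1,u_2,\ldots\in\mathbb R^m$, receiving a unit vector $e_j$ after each $u_j$, with the following property. If some $\nu\in[0,a]+\sigma T_n$ satisfies*
$$\langle e_j,\nu-u_j\rangle\le-2\sigma\qquad(j=1,\dots,k),$$
*then $k\le20n+10+10\log^+(\|a\|/\sigma)$.*

*Proof.* **The rule.** Work in $\mathbb R^{2m+1}$ with coordinates $z=(\xi,\zeta,\tau)$, and define the affine map
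$$\Pi(z)=\sigma(\xi-\zeta)+(\tau-1)a\in\mathbb R^m.$$
For an ellipsoid $E=z+MB$ with $M$ symmetric positive definite, and for a convex set $P$, put
$$
\operatorname{val}(E)=\log\det M-\sum_i(z_i-1),\qquad J(P)=\sup_{E\subseteq P}\operatorname{val}(E).
$$
Start with $P_0=\mathbb R^{2m+1}_+$. If $E\subseteq P_0$, then row $i$ of $M$ has norm at most $z_i$. Hadamard's inequality and $\log z_i\le z_i-1$ give $J(P_0)\le0$.

At step $j$, choose $E_j\subseteq P_{j-1}$ with $\operatorname{val}(E_j)\ge J(P_{j-1})-0.01$. This amounts to solving a convex program to constant accuracy. Let $z^j$ be the center of $E_j$, and propose $u_j=\Pi(z^j)$. On receiving $e_j$, set
$$P_j=P_{j-1}\cap\{z:\langle e_j,\Pi(z)-u_j\rangle\le0\}.$$
The new constraint is a proper halfspace with $z^j$ on its boundary. In particular, $P_j$ contains half of $E_j$, so $J(P_j)$ is finite.

**Each cut decreases $J$.** Let $E'\subseteq P_j$ be an ellipsoid. Lemma 3 applies to $E_j$ and $E'$. The penalty in $\operatorname{val}$ is affine in the center, so
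$$
J(P_{j-1})\ge\tfrac12\bigl(\operatorname{val}(E_j)+\operatorname{val}(E')+\log\tfrac98\bigr).
$$
Since $\log\frac98>0.11$, this gives $\operatorname{val}(E')\le J(P_{j-1})-0.1$. Therefore
$$J(P_k)\le-k/10. \tag{4}$$

**An ellipsoid that survives.** Write $\nu=\theta a+\sigma w$ with $\theta\in[0,1]$ and $w\in T_n$. Define an axis-parallel ellipsoid $E_\nu$ as follows.

- If $|w_i|\le1$, its center has $(\xi_i,\zeta_i)=(1+w_i/2,\,1-w_i/2)$, and the two semi-axes equal these two numbers. The contribution to $-\operatorname{val}$ is $-\log(1-w_i^2/4)\le2\psi(w_i)$.
- If $|w_i|>1$, its center has $(\xi_i,\zeta_i)=(1+(w_i)_+,\,1+(-w_i)_+)$, and both semi-axes equal $1$. The contribution is $|w_i|\le2\psi(w_i)$.
- In the last coordinate, the center is $1+\theta$ and the semi-axis is $1/\max\{1,\|a\|/\sigma\}$. The contribution is at most $1+\log^+(\|a\|/\sigma)$.

No semi-axis exceeds the corresponding coordinate of the center, so $E_\nu\subseteq P_0$. The map $\Pi$ sends the center to $\nu$.

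For each $i$, the squares of the two semi-axes sum to at most $5/2$. Hence, for every unit vector $e$,
$$\max_{z\in E_\nu}\langle e,\Pi(z)-\nu\rangle\le\sigma\sqrt{5/2+1}<2\sigma .$$
By the hypothesis on $\nu$, we get $E_\nu\subseteq P_k$. Thus $J(P_k)\ge-2n-1-\log^+(\|a\|/\sigma)$. Comparing with (4) proves the lemma. ∎

## 4. The level subroutine

To prove Theorems 1 and 3 together, we use a slightly more general setting. Let $Q\subseteq\mathbb R^m$ be closed and convex with $0\in Q$, and let $q:Q\to\mathbb R$. A call at $v\in Q$ returns an affine function $\ell_v$ satisfying (1) for all $\nu\in Q$. In particular, it reveals $q(v)=\ell_v(v)$. The *Lagrangian case* is $Q=\mathbb R^m_+$ with $q$ the dual function.

**Probe$(a,\Delta,n)$.** The input is a point $a\in Q$ already called, a number $\Delta>0$ and an integer $n\ge1$. Set
$$
\sigma=\tfrac12\sqrt{n\Delta/L},\qquad \Lambda=q(a)+2\Delta,\qquad W=Q\cap([0,a]+\sigma T_n).
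$$
Initialize $y=a$, $S=W$ and the cutting rule of Lemma 4. Repeat the following steps.

1. Let $u$ be the current proposal of the rule. Call at $v=(1-\frac1n)y+\frac1n\operatorname{proj}_W(u)$.
2. Replace $S$ by $S\cap\{\ell_v\ge\Lambda\}$. If $S=\varnothing$, return *empty*.
3. Let $w=\operatorname{proj}_S(u)$.
   - If $\|u-w\|>2\sigma$, make a *cut*: give the rule the vector $(u-w)/\|u-w\|$.
   - Otherwise make an *advance*: replace $y$ by $(1-\frac1n)y+\frac1nw$, and keep the proposal $u$.
4. If $2n$ advances have been made, call at $y$ and return *success* with the point $y$.

The set $W$ is compact and convex and contains $0$ and $a$. Hence $y$ and $v$ always lie in $W$.

**Lemma 5.** *Probe makes at most $33n+10\log^+(\|a\|/\sigma)$ calls. Moreover:*

*(a) On success, $q(y)\ge q(a)+\Delta$ and $\|y\|\le\|a\|+2n\sigma$.*

*(b) On "empty", $q(\nu)<q(a)+2\Delta$ for all $\nu\in W$.*

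*(c) On "empty" in the Lagrangian case, some mixture satisfies*
$$F<q(a)+2\Delta,\qquad \|G_+\|_s\le\frac{4\sqrt{L\Delta}}{n^{3/2-1/s}}.$$

*Proof.* At a cut with unit vector $e$, the projection inequality gives
$$\langle e,\nu-u\rangle\le-\|u-w\|<-2\sigma\qquad\text{for all }\nu\in S.$$
The sets $S$ are nested and are nonempty at every cut. So Lemma 4 bounds the number of cuts by $20n+10+10\log^+(\|a\|/\sigma)$. There are at most $2n+1$ other calls. This proves the bound on the number of calls.

(a) Consider an advance from $y$ to $y'$. Since $w\in W$,
$$\|y'-v\|=\tfrac1n\|w-\operatorname{proj}_W(u)\|\le\tfrac1n\|w-u\|\le2\sigma/n.$$
Using (1) and $\ell_v(w)\ge\Lambda$, we obtain
$$
q(y')\ge\ell_v(y')-\frac{2L\sigma^2}{n^2}\ge\Bigl(1-\frac1n\Bigr)q(y)+\frac\Lambda n-\frac{\Delta}{2n}.
$$
After $2n$ advances,
$$\Lambda-q(y)\le2\Delta(1-1/n)^{2n}+\Delta/2\le\Delta.$$
The bound on $\|y\|$ follows from $y\in W$ and (3).

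(b) Emptiness means that $\min_v\ell_v<\Lambda$ on $W$, where $v$ ranges over the points called in this Probe. Now use $q\le\ell_v$.

(c) The set $W$ is compact and convex, and $\min_v\ell_v<\Lambda$ on it. The minimax theorem therefore gives a mixture with
$$F+\langle G,\nu\rangle<\Lambda\qquad\text{for all }\nu\in W.$$
Taking $\nu=0$ gives the bound on $F$. Also $F+\langle G,a\rangle\ge q(a)$, by (1).

Let $r\in[1,2]$ satisfy $1/r+1/s=1$. By (3), $a+\xi\in W$ whenever $\xi\ge0$ and $\|\xi\|_r\le\sigma n^{1/r}$. For all such $\xi$ we thus have $\langle G,\xi\rangle<2\Delta$. Maximizing over $\xi$ gives $\sigma n^{1/r}\|G_+\|_s\le2\Delta$, which is the stated bound. ∎

## 5. Proofs of the upper bounds

**Round$(a,h,N)$.** The input is a point $a\in Q$ already called, a number $h>0$ and a power of two $N\ge1$. Put $K=3\log_2N$ and
$$\Delta_k=4Lh^2\,2^{-k},\qquad n_k=\lceil N2^{-|k|/3}\rceil .$$
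Perform stages $k=-K,\dots,K$ in order. In stage $k$, run Probe$(a,\Delta_k,n_k)$ repeatedly, replacing $a$ by $y$ after each success. End the stage at the first "empty" or at the fifth success.

The value of $\sigma$ in stage $k$ is $\sigma_k=h\,2^{-k/2}\sqrt{n_k}$.

**Lemma 6.** *If initially $\|a\|\le2hN^{3/2}$, then Round makes $O(N)$ calls.*

*Proof.* Summing a geometric series gives $\sum_kn_k\le9N+2K+1\le16N$. Also $hN^{-3/2}\le\sigma_k\le hN^2$. By Lemma 5(a), at all times
$$\|a\|\le2hN^{3/2}+10\sum_kn_k\sigma_k\le162\,hN^3.$$
By Lemma 5, the number of calls is at most
$$5\cdot33\cdot16N+50(2K+1)\log(162N^{9/2})=O(N).\qquad∎$$

**Lemma 7.** *Suppose $q$ attains its maximum $q^*$ over $Q$ at $\lambda^*$. Suppose also that, for some $p\in[1,2]$ and for the initial point $a$,*
$$\|\lambda^*\|_p\le hN^{1/2+1/p},\qquad q^*-q(a)\le\tfrac L2\|\lambda^*\|^2 .$$

*(a) From the end of stage $0$ onward, $q^*-q(a)\le8Lh^2$.*

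*(b) In the Lagrangian case, put $\varepsilon=8Lh/N^{3/2-1/s}$. At the end of the round, some mixture has $\|G_+\|_s\le\varepsilon$ and $F\le\hat q+\varepsilon^2/(8L)$.*

*Proof.* (a) For $k\le0$, the inequality $1/2+1/p\le3/2$ gives
$$\sigma_kn_k^{1/p}=h\,2^{|k|/2}n_k^{1/2+1/p}\ge hN^{1/2+1/p}.$$
By (3), $\lambda^*\in W$ in every Probe of these stages.

We show by induction that $q^*-q(a)\le4\Delta_k$ at the start of each stage $k\le0$. For $k=-K$ this holds because
$$\tfrac L2\|\lambda^*\|^2\le\tfrac12Lh^2N^3\le4\Delta_{-K}.$$
Given the bound at stage $k$, five successes would make $q(a)>q^*$, which is impossible. So the stage ends with "empty". Lemma 5(b) then gives $q^*-q(a)<2\Delta_k=4\Delta_{k+1}$.

At $k=0$ this bound is $8Lh^2$. Later stages cannot decrease $q(a)$.

(b) For $k\ge0$, the inequality $3/2-1/s\le3/2$ gives
$$
\frac{4\sqrt{L\Delta_k}}{n_k^{3/2-1/s}}=\frac{8Lh\,2^{-k/2}}{n_k^{3/2-1/s}}\le\varepsilon. \tag{5}
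$$
Let $U$ be the least value of $F$ among the current mixtures with $\|G_+\|_s\le\varepsilon$, or $+\infty$ if there is none. It never increases. We claim that at the start of each stage $k\ge0$,
$$\min\{q^*,U\}-q(a)\le4\Delta_k. \tag{6}$$
For $k=0$ this was shown in (a). Assume (6) at stage $k$, and consider how the stage ends.

- If it ends with "empty", Lemma 5(c) and (5) give $U<q(a)+2\Delta_k$.
- If it ends with five successes, then $\min\{q^*,U\}<q(a)$. Since $q(a)\le q^*$, this means $U<q(a)$.

In both cases $U<q(a)+2\Delta_k$ at the end of the stage, which gives (6) for $k+1$. After the last stage,
$$U<q(a)+2\Delta_K\le\hat q+\frac{8Lh^2}{N^3}\le\hat q+\frac{\varepsilon^2}{8L}.\qquad∎$$

### Proof of Theorem 1

The method uses the output rule of Section 2 and chooses its calls as follows.

1. Call at $0$. If $\Gamma=0$, then $x_0$ is optimal, and we stop. Otherwise call at $\lambda_0$.
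2. For each level $\varepsilon=\Gamma/4,\Gamma/8,\dots$ in turn, run
$$\text{Round}\Bigl(0,\ \frac{\varepsilon N^{3/2-1/s}}{8L},\ N\Bigr)\qquad\text{for }N=1,2,4,\dots$$
until a round ends with $V\le2\varepsilon$.

The method does not depend on $p$ or $\lambda^*$. Fix any choice of them, and put
$$R=\|\lambda^*\|_p,\qquad\rho=2+\frac1p-\frac1s\in[2,3],\qquad N_\varepsilon=(8LR/\varepsilon)^{1/\rho}.$$
Since $\varepsilon\le\Gamma\le LR$, we have $N_\varepsilon\ge1$.

If $N\ge N_\varepsilon$, the first hypothesis of Lemma 7 holds. The second holds by (2). Lemmas 7(b) and 2 then show that the round ends with
$$V\le\varepsilon+\frac{\varepsilon^2}{4\Gamma}\le2\varepsilon .$$
So level $\varepsilon$ uses only values $N<2N_\varepsilon$. By Lemma 6, it costs $O(N_\varepsilon)$ calls.

Since $N_{2\varepsilon}\le2^{-1/3}N_\varepsilon$, the total number of calls up to the end of level $\varepsilon$ is at most $C_1N_\varepsilon$, for an absolute constant $C_1\ge1$.

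Throughout level $\varepsilon$ we have $V\le4\varepsilon$. This follows from the exit condition of the previous level, or from $V\le\Gamma$ at the first level. If call $t$ belongs to level $\varepsilon$, then $t\le C_1N_\varepsilon$, and therefore
$$V\le4\varepsilon\le32\,C_1^3\,LR/t^\rho .$$
For $t\le2$, use $V\le\Gamma\le LR$. ∎

### Proof of Theorem 3

Put $q=-\varphi$, and let $\ell_v$ be its tangent plane at $v$. Then (1) holds on $Q$. Let $\lambda^*$ be a maximizer with $\|\lambda^*\|_p\le R$. Call at $0$ and compute
$$a=\arg\max_{\nu\in Q}\{\ell_0(\nu)-\tfrac L2\|\nu\|^2\}.$$
By (1) and strong concavity of this objective,
$$
q(a)\ge\ell_0(a)-\tfrac L2\|a\|^2\ge q^*-\tfrac L2\|\lambda^*\|^2+\tfrac L2\|a-\lambda^*\|^2 .
$$
Hence $q^*-q(a)\le\frac L2\|\lambda^*\|^2$ and $\|a\|\le2R$.

Call at $a$ and run Round$(a,h,N)$ with $h=R/N^{1/2+1/p}$. Lemmas 6 and 7(a) apply. They give error at most $8LR^2/N^{1+2/p}$ after at most $C_2N$ calls in total, for an absolute constant $C_2$.

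Take $N$ to be the largest power of two with $C_2N\le t$. If $t<C_2$, output the initial point $a$ after the first call; its error is at most $LR^2/2$. ∎

## 6. Proof of the lower bound

The dual functions of our instances are smoothed maxima of signed coordinates, as in [9]. Random offsets are also used in [14]. Here we must in addition hide the feasible point, because the method may output any point of $X$.

**Normalization.** Put $d=14t$. It suffices to treat
$$\alpha=1,\qquad\beta=\sqrt2,\qquad R=2d^{1+1/p}.$$
To obtain the general case, replace $X,f,g$ by $\kappa X$, $\alpha\kappa^2f(x/\kappa)$ and $(\beta\kappa/\sqrt2)\,g(x/\kappa)$. This scales multipliers by $\sqrt2\alpha\kappa/\beta$, so a suitable $\kappa>0$ gives any $R$. It scales both the violation and $LR$ by $\beta\kappa/\sqrt2$. In the normalized case, the claimed bound equals $\frac12d^{1/s-1}$.

**The instances.** Let $X$ be the probability simplex in $\mathbb R^d$. For data $(c_i,b_i)_{i\le d}$ with $|b_i|\le1$, put
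$$
f(x)=\tfrac12\|x\|^2+\langle c,x\rangle,\qquad g(x)=\bigl((b_ix_i)_{i\le d},\ (-b_ix_i)_{i\le d}\bigr).
$$
For a call at $\lambda=(\lambda',\lambda'')$, write $\eta=\lambda'-\lambda''$ and $H_i=c_i+b_i\eta_i$. The minimizer is
$$x_i=(\tau-H_i)_+,$$
where the *threshold* $\tau$ is the unique number with $\sum_i(\tau-H_i)_+=1$. In particular, $\tau-1\le\min_iH_i$.

*Deleting* coordinate $k$ means forcing $x_k=0$. The answer of the deleted problem does not depend on $(c_k,b_k)$. Uniqueness of the threshold gives the following fact.

> $(*)$ If $H_k$ is at least the threshold of the deleted problem, then the original and deleted problems return the same answer.

Fix the random seed of the method. We may assume that, on every sequence of answers, it makes exactly $t$ calls and outputs a point of $X$.

Choose all data independently, with $c_i$ uniform on $\{1,\dots,d\}$ and $b_i$ uniform on $\{-1,1\}$. The run on these data is the *base run*. The base program is infeasible and serves only for comparison.

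The *$k$-th planted instance* is obtained by replacing $(c_k,b_k)$ with $(d+1,0)$. Its only feasible point is the $k$-th vertex of $X$.

To find a multiplier for it, take $\eta_k=0$ and $\eta_i=b_i(d+2-c_i)$ for $i\ne k$. Then $H_k=d+1$, and $H_i=d+2$ for $i\ne k$. So the Lagrangian is minimized at the $k$-th vertex, where $g=0$. Thus $\lambda^*=(\eta_+,(-\eta)_+)$ is a multiplier, and
$$\|\lambda^*\|_p\le(d+1)d^{1/p}\le R.$$
On this instance, every $x\in X$ satisfies
$$\|g(x)_+\|_s\ge d^{1/s-1}(1-x_k). \tag{7}$$

**Comparing runs.** For each $k$, consider the run with coordinate $k$ deleted. Denote its queries and thresholds by $\eta^j$ and $\tau^j$, for $j\le t$. They are independent of $(c_k,b_k)$. Define the events
$$
A_k=\{\exists j:\ c_k+b_k\eta^j_k<\tau^j\},\qquad B_k=\{\exists j:\ \tau^j>d+1\}.
$$
By $(*)$ and induction on $j$, the deleted run agrees with the base run outside $A_k$. Likewise, it agrees with the $k$-th planted run outside $B_k$.

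We first show that
$$\sum_k\Pr(A_k)\le2t. \tag{8}$$
On $A_k$, let $j$ be the first index with $c_k+b_k\eta_k^j<\tau^j$. The $j$-th query of the base run is then also $\eta^j$. There are two possibilities.

- *$c_k+b_k\eta^j_k\in[\tau^j-1,\tau^j)$.* Conditionally on all data except $c_k$, each index $j$ permits at most one such value of $c_k$. So this case has probability at most $t/d$ for each $k$.
- *$c_k+b_k\eta^j_k<\tau^j-1$.* Since $\tau^j-1\le\min_{i\ne k}H_i$, the index $k$ is the unique minimizer of $H_i$ at call $j$ of the base run. In any base run, at most $t$ indices $k$ have this property.

Each case contributes at most $t$ to the sum, which proves (8).

Next, condition on all data other than $(c_k,b_k)$, and suppose $B_k$ holds with index $j$. With conditional probability at least $1/2$ we have $b_k\eta^j_k\le0$, and then $c_k+b_k\eta_k^j\le d<\tau^j$. Hence
$$\Pr(B_k)\le2\Pr(A_k). \tag{9}$$

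**Conclusion.** Outside $A_k\cup B_k$, the $k$-th planted run has the same output as the base run. That output has at most one coordinate exceeding $1/2$. By (8) and (9),
$$
\frac1d\sum_k\Pr\bigl(\hat x_k>\tfrac12\text{ on the $k$-th planted instance}\bigr)\le\frac{6t+1}{14t}\le\frac12 .
$$
Now average over the seed. For some $k$ and some fixed $k$-th planted instance, $\hat x_k\le1/2$ with probability at least $1/2$. Inequality (7) completes the proof of Theorem 2. ∎

## 7. Keeping linear convergence under local quadratic growth

Yu and Neely also prove an $O(\log(1/\varepsilon))$ convergence time when $q$ is locally quadratic at $\lambda^*$. We do not improve that order, but one method can have both guarantees. In this section, implied constants may depend on the instance.

Devote every second call to the dual gradient method with step size $1/L$, and include its answers in the mixtures. Extra calls cannot increase $V$, so Theorem 1 still holds with a larger absolute constant.

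Under local quadratic growth, the dual gradient iterates converge geometrically to $\lambda^*$ [1, Lemma 11]. Suppose a called point satisfies $\|\lambda-\lambda^*\|\le\delta\le1$. Then $\|g(x(\lambda))-g(x^*)\|\le L\delta$ by [1, Lemma 7]. Since $g(x^*)\le0$ and $\langle\lambda^*,g(x^*)\rangle=0$,
$$
\|g(x(\lambda))_+\|_s\le L\delta,\qquad f(x(\lambda))-q(\lambda)=-\langle\lambda,g(x(\lambda))\rangle=O(\delta).
$$
Lemma 2 gives $V=O(\delta)$. So the violation of the output decays geometrically, while $f(\hat x_t)\le f^*$ continues to hold.
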